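\documentclass[reqno,10pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\rob}{\mathfrak{r}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{The near-critical Ising model on a planar random geometric graph}
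\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the ferromagnetic Ising model on a fixed realisation of the planar random geometric graph with large mean degree $D$. At inverse temperatures $\beta=D^{-1}+O(D^{-2})$ we prove that the rescaled magnetisation converges to the Anderson $\Phi^4_2$ measure, the $\Phi^4$ model whose mass is a white noise. The two logarithmic divergences of this model cancel, and we deduce that the infinite graph has critical inverse temperature $\beta_c=D^{-1}+O(D^{-2})$. The proofs rest on the convergence of the Green function of the adjacency matrix, up to the diagonal, and on a coarse graining of the random-cluster model.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Real magnets contain impurities, and a basic task of statistical mechanics is to describe their effect near the Curie point. If the impurities do not break the symmetry between the two spin values, their main effect is to make the local critical temperature vary from place to place. Since the work of Harris and Lubensky \cite{HL}, physicists have modelled this by a Landau--Ginzburg field with a random mass,
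\begin{equation}\label{eq:formal}
\exp\Big(-\int \tfrac1{16}|\nabla\phi|^2-\tfrac12(a+\xi)\phi^2+\tfrac1{12}\phi^4\Big)\ud\phi ,
\end{equation}
where $\xi$ is a frozen white noise and $a\in\RR$ measures the temperature.

Without disorder, the passage from spins to fields is well understood for interactions of long but finite range, known as Kac potentials. Suppose that each spin of $\ZZ^2$ interacts with about $D$ others. The critical inverse temperature then satisfies $D\beta_c\to1$ \cite{CP,BZ}. Cassandro, Marra and Presutti \cite{CMP} proved that fluctuations move it away from the mean field value,
\begin{equation}\label{eq:cmp}
D\beta_c-1\geq cD^{-1}\log D ,
\end{equation}
and related this shift to the Wick renormalisation of the $\Phi^4_2$ model. Convergence to $\Phi^4_2$ was proved by Mourrat and Weber \cite{MW} for the Glauber dynamics and by Hairer and Iberti \cite{HI} for the Gibbs measure. See \cite{GMW} for three dimensions.

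On the continuum side, the quadratic part of \eqref{eq:formal} is given by the Anderson Hamiltonian $\frac18\Delta+\xi$, which in the plane needs a renormalisation of its own \cite{AC,Lab,GUZ,MvZ}. Its free field was studied in \cite{BDM}. The quartic perturbation, called the Anderson $\Phi^4_2$ measure, was constructed on the torus in \cite{BDZ,EMR}. This leaves the question that we address here: is \eqref{eq:formal} the scaling limit of a disordered spin system, and at which temperature?

To our knowledge no such derivation was available. Continuum limits of the Ising model are known for a random magnetic field \cite{CSZ,BS}, where the noise couples to $\phi$ and one can expand around the pure model. In \eqref{eq:formal} the noise couples to $\phi^2$, and the first term of this expansion already diverges.

We work with the simplest amorphous magnet. Spins sit at the points of a planar Poisson process, and two spins interact if their distance is below a given radius. The underlying graph is the random geometric graph of Gilbert \cite{Gil}, and its only parameter is the mean degree $D$. The existence of a phase transition on this graph is discussed in \cite{DKKP}. Comparison with self-avoiding walks \cite{Fis} and with spread-out percolation \cite{Pen} shows that $D\beta_c\to1$, without a rate.

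We prove two results. First, in regions containing of the order of $D^2$ spins and for $D\beta-1$ of order $D^{-1}$, the quenched law of the magnetisation converges to \eqref{eq:formal}, with $\xi$ the limit of the density fluctuations of the points (Theorem~\ref{thm:scaling}). Second, the true critical point lies in this window (Theorem~\ref{thm:critical}):
\[
0\leq D\beta_c-1\leq CD^{-1}.
\]
In particular the logarithm in \eqref{eq:cmp} is absent. Up to the width of the critical window, the planar graph orders at the same temperature as a Poisson tree or an Erd\H{o}s--R\'enyi graph, for which $D\tanh\beta_c=1$ \cite{Lyo,DM}.

The analytic core of the proof is that the upper spectral edge of the adjacency matrix is described by the Anderson Hamiltonian. The closest results are those of Klimek and Rosati \cite{KR}, who prove resolvent convergence for an averaging operator perturbed by a random potential in dimensions one and two, and of Chakraborty and Luh \cite{CL}, who treat one-dimensional band random graphs. As in \cite{KR}, we treat separately the scales above and below the range of the averaging. In our case the disorder lies in the vertex set itself, and we also need the Green function on the diagonal (Theorem~\ref{thm:green}).

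\subsection*{Discussion}
Two effects compete. Thermal fluctuations lower the critical temperature by a relative amount of order $D^{-1}\log D$, as on the lattice. Regions of high density push the spectral edge of the adjacency matrix upwards, which raises the critical temperature. Both effects are measured by the diagonal of the same Green function, and for a Poisson process their coefficients agree. The disorder nevertheless survives in the limit, see Remark~\ref{rem:random}. We do not prove that $D(D\beta_c-1)$ converges, nor that it stays away from zero.

\subsection*{Structure of the paper}
Section~\ref{sec:model} contains the definitions and the main results. Section~\ref{sec:scaling} derives the scaling limit from the Green function estimates, and Section~\ref{sec:critical} locates the critical temperature. The Green function estimates are proved in Sections~\ref{sec:twoscale} and~\ref{sec:anderson}, with the probabilistic input postponed to Appendix~\ref{app}.

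\section{Model and main results}\label{sec:model}

\subsection{Notation}
We write $B_s$ for the closed disc of radius $s$ about the origin, and $H^s$, $W^{s,p}$ for the Bessel potential spaces on $\RR^2$. Throughout, $U$ is a bounded open rectangle, $U'$ is its open $4$-neighbourhood, and $r>0$ is small. Functions on $U$ are extended by zero. We set
\[
k=\tfrac1\pi 1_{B_1},\qquad K(x)=r^{-2}k(x/r),\qquad L(x)=\tfrac4\pi\log\tfrac1{|x|},
\]
so that $-\frac18\Delta L=\delta_0$. Fix a smooth radial function $\eta$, equal to $1$ on $B_{1/2}$ and supported in $B_{3/4}$. For $0<\ell\le1$ define $g^\ell$ and $\vr^\ell\in C_c^\infty$ by
\[
g^\ell(x)=\eta(x/\ell)L(x/\ell),\qquad -\tfrac18\Delta g^\ell=\delta_0-\vr^\ell .
\]
We omit the index $\ell$ when it equals $1$. We use two standard facts: multiplication by a $C^{3/4}$ function is continuous on $H^{\pm1/2}$, and the product maps $H^{3/4}\times H^{3/4}$ continuously to $H^{1/2}$.

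\subsection{The Ising model on the random geometric graph}
Let $\mX$ be a Poisson process on $\RR^2$ of intensity $r^{-4}$. Two distinct points are joined by an edge if their distance is at most $r$. The mean degree is
\[
D=\pi r^{-2},
\]
and every planar Poisson geometric graph with mean degree $D$ is a dilation of this one. The empirical measure and its fluctuation field are
\[
\mu=r^4\sum_{x\in\mX}\delta_x,\qquad \xi_r=r^{-2}(\mu-\mathrm{d}x).
\]

\begin{definition}
Given $\mX$, the Ising model in $U$ with free boundary conditions is the probability measure on $\{\pm1\}^{\mX\cap U}$ proportional to $\exp(\beta\sum\sigma_x\sigma_y)$, where the sum runs over the edges with both ends in $U$. For $a\in\RR$ we denote by $\nu_{r,a}^U$ the law, given $\mX$, of
\[
\Phi_r=r^3\sum_{x\in\mX\cap U}\sigma_x\delta_x\qquad\text{at}\qquad \beta=\frac{1+ar^2}{D}.
\]
\end{definition}

\subsection{The critical window}
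Let $\xi$ be a white noise on $\RR^2$. We define the Anderson Hamiltonian through its quadratic form as in \cite{GUZ,MvZ}, using the exponential transform of \cite{HaLa}. Put
\[
X=g*\xi,\qquad w=e^X,\qquad V=\vr*\xi+\tfrac18\wick{|\nabla X|^2}-\textstyle\int g\vr,\qquad Z=w^2V .
\]
Almost surely $w\in C^{3/4}_{\rm loc}$ and $Z\in H^{-1/2}_{\rm loc}$, see Appendix~\ref{app}. Hence for all large $m$ the form
\begin{equation}\label{eq:form}
\mE(f)=\tfrac18\int w^2|\nabla f|^2+\langle mw^2-Z,f^2\rangle,\qquad f\in H^1_0(U),
\end{equation}
is equivalent to $\|f\|_{H^1}^2$. The Anderson Hamiltonian $\mH$ is the selfadjoint operator on $L^2(U)$ determined by $\langle wf,(m-\mH)wf\rangle=\mE(f)$. It is the limit of $\frac18\Delta+\xi_\ve-C_\ve$ with Dirichlet conditions, for mollifications $\xi_\ve$ and suitable constants $C_\ve$ \cite{MvZ}. Let $G$ be the kernel of $(m-\mH)^{-1}$ and let
\[
\rob(x)=\lim_{y\to x}\big(G(x,y)-L(x-y)\big),\qquad x\in U,
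\]
be its Robin function. This limit is shown to exist in Section~\ref{sec:anderson}.

\begin{definition}\label{def:phi4}
Given $\xi$, let $\nu_G$ be the centred Gaussian measure with covariance $G$. The Anderson $\Phi^4_2$ measure is the probability measure
\[
\nu_a^U\propto e^{-S_a}\,\nu_G,\qquad S_a(\phi)=\frac1{12}\int_U\wick{\phi^4}-\frac12\int_U(a+m-\rob)\,\wick{\phi^2},
\]
where Wick powers are taken with respect to $\nu_G$.
\end{definition}

The term $\rob$ undoes the dependence of the Wick ordering on $x$ and on $\xi$, which is not present in \eqref{eq:formal}. Section~\ref{sec:scaling} shows that $e^{-S_a}$ has all moments and that $\nu_a^U$ is the same for all large $m$.

\begin{theorem}\label{thm:scaling}
For every rectangle $U$ and every $a\in\RR$, the pair $(\xi_r,\nu^U_{r,a})$ converges in law to $(\xi,\nu_a^U)$ as $r\to0$. The first component takes values in $H^{-2}_{\rm loc}$, and the second in the probability measures on $H^{-2}$ with the topology of weak convergence.
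\end{theorem}

\begin{remark}\label{rem:random}
The limit does depend on $\xi$. Adding to $\xi$ a test function equal to $t$ on $U'$ replaces $\mH$ by $\mH+t$, hence $\nu_a^U$ by $\nu_{a+t}^U$. If $\nu_a^U$ were deterministic, the Cameron--Martin theorem would give $\nu_a^U=\nu^U_{a+t}$ for all $t$. This contradicts Proposition~\ref{prop:low} below.
\end{remark}

\subsection{The critical temperature}
Let $\langle\cdot\rangle_\beta^+$ be the plus state on the infinite graph, and set
\[
\beta_c(D)=\inf\{\beta\ :\ \langle\sigma_x\rangle^+_\beta>0\text{ for some }x\in\mX\}.
\]
This quantity is almost surely constant, by ergodicity.

\begin{theorem}\label{thm:critical}
There is a constant $C$ such that for all sufficiently large $D$
\[
\frac1D\le\beta_c(D)\le\frac1D+\frac C{D^2}.
\]
\end{theorem}

The lower bound is a direct consequence of \cite{Fis}. The new part is the upper bound.

\subsection{Proof methods}
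To compare functions on the graph with functions on the plane we use a transport map, as in \cite{GTS}. Tile $\RR^2$ by square cells of side $r^{3/2}$. Cut a cell that contains $j\ge1$ points into $j$ strips of equal area, and let $\tau$ send the strips to these points, one to each. On empty cells let $\tau$ be the identity. Let $\rho$ be the function which on each cell equals its $\mu$-mass divided by its area. Then
\[
\int f\ud\mu=\int\tilde f\rho\ud x,\qquad \tilde f=f\circ\tau .
\]
For kernels we set $\tilde G(x,y)=G(\tau x,\tau y)$. Objects defined on $\mX\cap U$ are extended by zero.

Let $T$ be the matrix $T_{xy}=r^4K(x-y)$ indexed by $\mX\cap U$. Thus $DT$ is the adjacency matrix plus the identity.

\begin{theorem}\label{thm:green}
There are deterministic constants $c_r=\frac4\pi\log\frac1r+O(1)$ with the following property. Along any sequence $r\to0$, the point processes can be coupled with $\xi$ so that almost surely $\xi_r\to\xi$ in $H^{-2}_{\rm loc}$ and, for every large $m$ and all small $r$:
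\begin{itemize}
\item[i)] $|\rho-1|\le r^{1/4}$ on $U'$, and $\mA=r^{-2}(1-T)+c_r+m$ is positive definite.
\item[ii)] Let $G_r(x,y)=r^{-4}(\mA^{-1}T)_{xy}$ and $\rob_r(x)=G_r(x,x)-c_r$. Then $\max|\rob_r|\lesssim\log^2\frac1r$, and for all $p<\infty$
\[
\tilde G_r\to G\ \text{ in }L^p(\RR^4),\qquad\tilde\rob_r\to\rob\ \text{ in }L^p(\RR^2).
\]
\item[iii)] $\|\tilde G_r(\cdot,\cdot+z)-\tilde G_r\|_{L^2(\RR^4)}\lesssim(|z|+r)^{1/4}$ for all $z\in\RR^2$.
\end{itemize}
The implicit constants may depend on $m$ and on the realisation, but not on $r$.
\end{theorem}

Given this result, we represent the spins by a Gaussian field. The usual Hubbard--Stratonovich transform does not apply, since $T$ is not positive semidefinite. We therefore transform only a positive semidefinite part of the interaction. What remains is a ferromagnet at high temperature, whose free energy can be expanded.

\section{Scaling to the Anderson $\Phi^4_2$ measure}\label{sec:scaling}

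We begin with the expansion at high temperature. Here $|\cdot|$ is the Euclidean norm.

\begin{lemma}\label{lem:high}
Let $J$ be a symmetric matrix indexed by at most $C_0r^{-4}$ sites, with zero diagonal, $0\le J_{xy}\le r^2$ and $\sum_yJ_{xy}\le\frac45$. Let $\Lambda(h)=\log\langle e^{h\cdot\sigma}\rangle$, where $\langle\cdot\rangle$ has weights $e^{\sigma\cdot J\sigma/2}$. Put $\chi=(1-J)^{-1}$, $v_x=(\chi J)_{xx}$ and $y=\chi h$. The following hold with constants depending only on $C_0$.
\begin{itemize}
\item[i)] For all $h$,
\[
\Lambda(h)\le\tfrac12h\cdot\chi h-c\sum_x\min(y_x^2,y_x^4)+C(1+r^2|y|^2).
\]
\item[ii)] If $\|y\|_\infty\le r^{9/10}$, then
\[
\Lambda(h)=\tfrac12h\cdot\chi h-\tfrac12\sum_xv_xy_x^2-\tfrac1{12}\sum_xy_x^4+O(r^{9/10}).
\]
\end{itemize}
\end{lemma}

\begin{proof}
\textit{Step 1.} Let $\langle\cdot\rangle_h$ be the measure with external field $h$, and let $\sm=\langle\sigma\rangle_h=\nabla\Lambda(h)$. The Dobrushin matrix of this measure is bounded entrywise by $J$, so its row and column sums are at most $\frac45$. Under this condition Gaussian concentration holds \cite[Theorem~1]{Kul}, and gives uniformly in $h$
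\begin{equation}\label{eq:conc}
\|\alpha\cdot(\sigma-\sm)\|_{L^p}\le C_p|\alpha|\qquad\text{for all vectors }\alpha .
\end{equation}
Write $H=h+J\sigma=z+Y$ with $z=h+J\sm$. Then $\|Y_x\|_{L^p}\lesssim r$. Since $\sm_x=\langle\tanh H_x\rangle_h$,
\begin{equation}\label{eq:callen}
\sm_x=\tanh z_x+\tfrac12\tanh''(z_x)\langle Y_x^2\rangle_h+\tfrac16\tanh'''(z_x)\langle Y_x^3\rangle_h+O(r^4).
\end{equation}

\textit{Step 2.} Let $I(t)=\int_0^t\operatorname{artanh}$, and consider the mean field free energy
\[
\Lambda^*(h)=\max_{\|t\|_\infty\le1}\Big\{h\cdot t+\tfrac12t\cdot Jt-\sum_xI(t_x)\Big\}.
\]
The problem is strictly concave, and its maximiser $\sm^*=\nabla\Lambda^*(h)$ solves $\sm^*=\tanh(h+J\sm^*)$. By \eqref{eq:conc} the Hessian of $\Lambda$ is bounded, so $|z|\lesssim|h|$. By \eqref{eq:callen} we have $|\sm_x-\tanh z_x|\lesssim r^2|z_x|+r^3$. Since $\|J\|\le\frac45$, it follows that $|\sm-\sm^*|\lesssim r^2|h|+r$. Integrating from $h=0$ gives $|\Lambda-\Lambda^*|\lesssim1+r^2|y|^2$. On the other hand $I(t)\ge t^2/2+t^4/12$, so completing the square yields
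\[
\Lambda^*(h)\le\tfrac12h\cdot\chi h-\min_t\sum_x\Big(\tfrac1{10}(t_x-y_x)^2+\tfrac1{12}t_x^4\Big).
\]
This proves i).

\textit{Step 3.} Suppose that $\|y\|_\infty\le\ve=r^{9/10}$. From $|\sm_x|\le|z_x|+Cr$ we get $\|\sm\|_\infty+\|z\|_\infty\lesssim\ve$, hence $\|H_x\|_{L^p}\lesssim\ve$. Fix $x$ and let $\alpha_j=(\chi J)_{xj}\ge0$. Then $\sum_j\alpha_j\lesssim1$. Since $J_{xx}=0$, we also have $\sum_j\alpha_jJ_{xj}=v_x\lesssim r^2$. The variable $\sum_j\alpha_j(\sigma_j-\tanh H_j)$ is centred, and $\sum_j\alpha_j(\sigma_j-H_j)$ equals $Y_x$ up to a constant. Therefore
\[
Y_x=\sum_j\alpha_j(\sigma_j-\tanh H_j)+O_{L^p}(\ve^3).
\]
Let $\partial_jF=\frac12(F|_{\sigma_j=1}-F|_{\sigma_j=-1})$. Conditioning on all spins but $\sigma_j$ gives
\[
\langle(\sigma_j-\tanh H_j)F\rangle_h=\langle(1-\tanh^2H_j)\partial_jF\rangle_h .
\]
We apply this with $\partial_jY_x=J_{xj}$ and $\partial_jY_x^2=2J_{xj}(Y_x-J_{xj}\sigma_j)$. Since $\langle Y_x\rangle_h=0$, we find
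\[
\langle Y_x^2\rangle_h=v_x+O(r\ve^3),\qquad\langle Y_x^3\rangle_h=O(r^4).
\]
Now \eqref{eq:callen} reads $(1-J)\sm=h-z^3/3-vz+O(r^4)$ in the supremum norm. Thus $z=y+O(\ve^3)$ and
\[
\nabla\Lambda(h)=y-\chi\big(y^3/3+vy\big)+O(r^4).
\]
We integrate along the segment from $0$ to $h$. The error is $O(r^4\|h\|_{\ell^1})=O(\ve)$, which proves ii).
\end{proof}

The next lemma is a uniform version of Nelson's estimate, see \cite[Chapter~V]{Sim}.

\begin{lemma}\label{lem:nelson}
Let $\phi_r$ be centred Gaussian fields supported within distance $1$ of $U$. Suppose that their covariances satisfy $C_r\to G$ in every $L^p$, $p<\infty$, and
\[
\|C_r(\cdot,\cdot+z)-C_r\|_{L^2}\lesssim(|z|+r)^{1/4}.
\]
Let $b_r\to b$ in every $L^p$, let $\rho_r\to1$ uniformly on $U'$, and let $\psi$ be bounded. Then
\[
S_r=\int\Big(\tfrac1{12}\wick{\phi_r^4}-\tfrac12b_r\wick{\phi_r^2}-\psi\phi_r\Big)\rho_r\ud x
\]
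converges in law to the corresponding variable $S$ under $\nu_G$. Moreover $\PP(S_r<-t)\lesssim e^{-t^2}$ for $0\le t\le r^{-1/100}$, and $\PP(S<-t)\lesssim e^{-t^2}$ for all $t\ge0$.
\end{lemma}

\begin{proof}
For $r\le\delta\le1$ let $\Pi$ average over the squares of a grid of mesh $\delta$. Define $S_r^\delta$ with $\Pi\phi_r$ in place of $\phi_r$. The kernels $C_r\Pi$ and $\Pi C_r\Pi$ are bounded in every $L^p$, and differ from $C_r$ by $O(\delta^{1/4})$ in $L^2$. Wick's formula and H\"older's inequality therefore give $\|S_r-S_r^\delta\|_{L^2}\lesssim\delta^{1/8}$. The same bounds hold for the limit, with $r=0$. For fixed $\delta$, the variable $S_r^\delta$ is a polynomial with convergent coefficients in a Gaussian vector with convergent covariance. This proves the convergence in law.

The variance of $\Pi\phi_r(x)$ is at most $\delta^{-4/p}\|C_r\|_{L^p}$. Taking $p=800$ and minimising the integrand pointwise, we get $S_r^\delta\ge-C\delta^{-1/100}$ for some $C\geq1$. By hypercontractivity,
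\[
\PP\big(S_r<-C\delta^{-1/100}-1\big)\le\PP(|S_r-S_r^\delta|>1)\lesssim\exp(-c\delta^{-1/16}).
\]
The tail bounds follow by choosing $\delta$ such that $C\delta^{-1/100}+1=t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scaling}]
Fix a realisation of the coupling of Theorem~\ref{thm:green} and a large $m$. It suffices to show that $\nu_{r,a}^U\to\nu_a^U$ weakly. We abbreviate
\[
\vt=1+ar^2,\qquad M=c_r+m,\qquad\lambda=(1+Mr^2)^{-1}.
\]

\textit{Step 1: A Gaussian representation.} The function $k_1=\frac4{\pi^2}1_{B_{1/2}}*1_{B_{1/2}}$ is positive definite. It satisfies $0\le k_1\le k$, $k_1(0)=k(0)$ and $\int k_1=\frac14$. Let $(T_1)_{xy}=r^2k_1((x-y)/r)$ and $T_0=T-T_1$. By Theorem~\ref{thm:green}~i) the row sums of $T_0$ are at most $\frac34+o(1)$. Hence Lemma~\ref{lem:high} applies to $J=\vt T_0$.

The Ising weights are proportional to $e^{\vt\sigma\cdot T\sigma/2}$. So if $\theta$ is a centred Gaussian vector with covariance $T_1$ and $\psi$ is smooth, then
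\[
\int e^{\Phi(\psi)}\ud\nu_{r,a}^U=\frac{\EE e^{\Lambda(h)}}{\EE e^{\Lambda(\sqrt\vt\theta)}},\qquad h=\sqrt\vt\,\theta+r^3\psi .
\]
Let $R=(\lambda^{-1}-T)^{-1}$ and $R_0=(\lambda^{-1}-T_0)^{-1}$. Since $R_0^{-1}-T_1=r^2\mA$ is positive definite, we may tilt the law of $\theta$ by $e^{\theta\cdot R_0\theta/2}$. From now on $\EE$ refers to the tilted law. Then
\begin{equation}\label{eq:ratio}
\int e^{\Phi(\psi)}\ud\nu_{r,a}^U=\frac{\EE e^{W(\psi)}}{\EE e^{W(0)}},\qquad W(\psi)=\Lambda(h)-\tfrac12\theta\cdot R_0\theta .
\end{equation}
The vector $R_0\theta$ now has covariance $R_0(T_1+T_1R_0T_1+\cdots)R_0=R-R_0$. Using $R=\lambda+\lambda RT$ and the same identity for $R_0$, we see that $\phi=r^{-1}R_0\theta$ has covariance
\[
C_r=\lambda(G_r-G_r^0),\qquad G^0_r(x,y)=r^{-2}(R_0T_0)_{xy}.
\]
The matrix $R_0$ has nonnegative entries and bounded row sums. Hence $0\le G_r^0\lesssim1$ and $\int G_r^0(x,y)\mu(\mathrm{d}y)\lesssim r^2$. By Theorem~\ref{thm:green}, the field $\tilde\phi$ satisfies the assumptions of Lemma~\ref{lem:nelson}, and $C_r(x,x)\lesssim\log^2\frac1r$.

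\textit{Step 2: Large fields.} In both the $\ell^2$ and the $\ell^\infty$ operator norm,
\begin{equation}\label{eq:chi}
\vt\chi=(\vt^{-1}-T_0)^{-1}=R_0+(M+a)r^2R_0^2+O(M^2r^4).
\end{equation}
Hence $y=\chi h$ satisfies $\|y-r\phi\|\lesssim Mr^3(1+\|\phi\|)$, both in $L^2(\mu)$ and in the supremum norm, and
\begin{equation}\label{eq:quad}
\tfrac12h\cdot\chi h-\tfrac12\theta\cdot R_0\theta=\int\Big(\tfrac12(M+a)\phi^2+\psi\phi\Big)\ud\mu+O\big(r(1+\|\phi\|_{L^2(\mu)}^2)\big).
\end{equation}
There are $O(r^{-4})$ sites, so Lemma~\ref{lem:high}~i) gives, for every $\phi$,
\begin{equation}\label{eq:crude}
W(\psi)\le CM+\sum_x\big(CMr^2y_x^2-c\min(y_x^2,y_x^4)\big)\lesssim M^2 .
\end{equation}
For small $r$, the event $\{\|\phi\|_\infty\le r^{-1/20}\}$ has probability at least $1-\exp(-r^{-1/11})$.

\textit{Step 3: Small fields.} On this event Lemma~\ref{lem:high}~ii) applies. By \eqref{eq:chi} we have $r^{-2}v_x=G_r^0(x,x)+O(Mr^2)$. Together with \eqref{eq:quad} this gives, uniformly on the event,
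\[
W(\psi)=\int\Big(\tfrac12\big(M+a-G^0_r(x,x)\big)\phi^2-\tfrac1{12}\phi^4+\psi\phi\Big)\ud\mu+o(1).
\]
Wick ordering the quartic term adds $-\frac12C_r(x,x)\phi^2$ to the integrand, up to constants. The coefficient of $\frac12\phi^2$ becomes
\[
M+a-G_r^0(x,x)-C_r(x,x)=a+m-\rob_r(x)+O(r).
\]
Here the divergent constant $c_r$ has cancelled. Let $S_r(\psi)$ be the variable of Lemma~\ref{lem:nelson} built from $\tilde\phi$, $\rho$ and $b_r=((a+m)1_U-\rob_r)\circ\tau$. We have shown that
\[
W(\psi)=\kappa_r-S_r(\psi)+o(1)
\]
on the event, for a constant $\kappa_r=O(\log^4\frac1r)$ that does not depend on $\psi$.

\textit{Step 4: Conclusion.} Minimising the integrand shows that $S_r(\psi)\ge-C\log^4\frac1r$ for every $\phi$. By this bound and \eqref{eq:crude}, the complement of the event contributes $o(1)$ to both $\EE e^{W(\psi)-\kappa_r}$ and $\EE e^{-S_r(\psi)}$. By the same bound and Lemma~\ref{lem:nelson}, the variables $e^{-S_r(\psi)}$ are uniformly integrable and converge in law. Hence \eqref{eq:ratio} converges to $\int e^{\phi(\psi)}\ud\nu^U_a$. In particular this limit does not depend on $m$.

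It remains to check tightness. The two-point function of the spins is nonnegative. So the second moment of $|\Phi_r(e^{i\zeta\cdot})|$ is at most that of $\Phi_r(1)$, which is bounded. Thus $\|\Phi_r\|_{H^{-3/2}}$ has bounded second moments. Since $\Phi_r$ is supported in $U$, this gives tightness in $H^{-2}$.
\end{proof}

\section{The critical temperature}\label{sec:critical}

We first show that for large $a$ the continuum model is magnetised in the whole rectangle, without interfaces.

\begin{proposition}\label{prop:low}
For almost every $\xi$, the variable $|\phi(1)|/\sqrt{3a}$ converges to $|U|$ in probability under $\nu_a^U$ as $a\to\infty$.
\end{proposition}

\begin{proof}
The first two steps follow the variational approach of \cite{BG}, and the last one is the argument of Modica and Mortola \cite{Mod}.

\textit{Step 1.} The Cameron--Martin space of $\nu_G$ consists of the functions $wf$ with $f\in H^1_0(U)$, with squared norm $\mE(f)$. We use Talagrand's inequality on Gaussian spaces \cite{Tal,FU}. It provides a coupling of $Y\sim\nu_G$ and $\phi\sim\nu^U_a$ under which the expected squared Cameron--Martin norm of $\phi-Y$ is at most twice the relative entropy. Write $\phi-Y=u=\sqrt{3a}\,v$ with $v=wf$. For any deterministic $u_0=\sqrt{3a}\,wf_0$,
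\begin{equation}\label{eq:var}
\EE\big[\tfrac{3a}2\mE(f)+S_a(Y+u)\big]\le-\log\int e^{-S_a}\ud\nu_G\le\tfrac{3a}2\mE(f_0)+\EE S_a(Y+u_0).
\end{equation}
The second inequality follows from the Cameron--Martin formula and Jensen's inequality.

Let $b=m-\rob$. Since $G$ and $b$ lie in every $L^p$, the distributions $bY$ and $\wick{Y^j}$, $j\le3$, have all moments in $W^{-1/16,4}$, and the mollified Wick powers converge in this space. The binomial formula for Wick powers gives
\[
\tfrac{3a}2\mE(f)+S_a(Y+u)=S_a(Y)-\tfrac34a^2|U|+a^{3/2}I_a(f)+\mathcal R,
\]
where, with $\ve=a^{-1/2}$,
\begin{align*}
I_a(f)&=\frac{3\ve}2\mE(f)+\frac3{4\ve}\int_U(v^2-1)^2,\\
\mathcal R&=\sqrt3a^{3/2}\langle Y,v^3-v\rangle+\tfrac12\langle\wick{Y^2}-b,u^2\rangle+\langle\tfrac13\wick{Y^3}-bY,u\rangle .
\end{align*}

\textit{Step 2.} Let $a\ge1$ and $E=1+I_a(f)$. Then
\[
\|v^2-1\|_{L^2(U)}\lesssim a^{-1/4}E^{1/2},\qquad\|v\|_{L^4}\lesssim E^{1/4},\qquad\|f\|_{H^1}\lesssim a^{1/4}E^{1/2}.
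\]
Hence $\|v^3-v\|_{L^{4/3}}\lesssim a^{-1/4}E^{3/4}$ and $\|v\|_{L^{4/3}}+\|v^2\|_{L^{4/3}}\lesssim E^{3/4}$. For $j\le3$ we also have
\[
\|v^j\|_{W^{1/2,4/3}}\lesssim\|f^j\|_{H^{1/2}}\lesssim\|f\|^j_{H^1}\lesssim a^{3/4}E^{3/2}.
\]
Interpolating with weights $\frac78$ and $\frac18$, we find $|\mathcal R|\le\mathcal Ya^{11/8}E^{27/32}$, where $\mathcal Y$ has all moments, uniformly in $a$. Young's inequality gives $|\mathcal R|\le a^{11/8}(E+\mathcal Y^{32/5})$. The same bound holds for $f_0$, so \eqref{eq:var} implies
\begin{equation}\label{eq:near}
1+\EE I_a(f)\le(1+o(1))(1+\inf I_a).
\end{equation}

\textit{Step 3.} Let $w_\ve$ be a mollification of $w$ at scale $\ve$. Then $|w-w_\ve|\lesssim\ve^{3/4}$ and $|\nabla w_\ve|\lesssim\ve^{-1/4}$ on $U$. For any $\delta>0$, the second term of \eqref{eq:form} is bounded in absolute value by $\delta\|\nabla f\|_{L^2}^2+C_\delta\|f\|_{L^2}^2$. Therefore, uniformly in $f$,
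\[
1+I_a(f)=(1+o(1))\big(1+\mM_\ve(w_\ve f)\big),\quad \mM_\ve(v)=\int_U\frac{3\ve}{16}|\nabla v|^2+\frac3{4\ve}(v^2-1)^2 .
\]
Let $\Psi(t)=\frac34\int_0^t|1-s^2|\ud s$, so that $\Psi(\pm1)=\pm\frac12$. Then $\mM_\ve(v)\ge\int|\nabla\Psi(v)|$, with equality for $v=\tanh(2\dist(\cdot,U^c)/\ve)$. By the coarea formula, the infimum of $\mM_\ve$ over $H_0^1(U)$ is at most $\frac12\Per(U)$. So \eqref{eq:near} shows that the nonnegative variable $\mM_\ve(w_\ve f)-\inf\mM_\ve$ tends to zero in probability.

Consider now any $v_\ve\in H^1_0(U)$ with $\mM_\ve(v_\ve)\le\frac12\Per(U)+o(1)$. The functions $\Psi(v_\ve)$ are bounded in $BV(\RR^2)$. Along a subsequence we thus have $v_\ve\to1_{E_+}-1_{E_-}$ in $L^1$, for a partition $U=E_+\cup E_-$. Lower semicontinuity and the coarea formula give
\[
\Per(U)\ge\Per(E_+)+\Per(E_-)=\Per(U)+2\Per(E_+;U).
\]
Since $U$ is connected, one of $E_\pm$ is a null set. It follows that $|\int w_\ve f|\to|U|$ in probability, and the same holds for $|\int v|$. Finally $\phi(1)=Y(1)+\sqrt{3a}\int v$.
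\end{proof}

For the random-cluster model and its Edwards--Sokal coupling with the Ising model we refer to \cite{Gri}.

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
\textit{Step 1: The lower bound.} On a finite graph, $\langle\sigma_x\sigma_y\rangle$ is at most the sum of $(\tanh\beta)^{\rm length}$ over the self-avoiding paths from $x$ to $y$ \cite{Fis}. Apply this after identifying all vertices at graph distance at least $N$ from $x$. We get
\[
\langle\sigma_x\rangle_\beta^+\le\sum_{j\ge N}(\tanh\beta)^js_j(x),
\]
where $s_j(x)$ counts the self-avoiding paths of length $j$ from $x$. By the Mecke formula, $s_j(x)$ has Palm expectation $D^j$. Hence $\langle\sigma_x\rangle^+_\beta=0$ almost surely if $D\tanh\beta<1$, and $\beta_c\ge1/D$.

\textit{Step 2: Large clusters.} Fix $\delta>0$ and let $N_0=\sqrt{3a}\,r^{-3}$. Let $U$ be a unit square or a $2\times1$ rectangle. By Proposition~\ref{prop:low} and Theorem~\ref{thm:scaling} we can choose $a$ such that, for all small $r$, the event
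\[
\mathcal G=\Big\{\Big|\,\big|\textstyle\sum_x\sigma_x\big|-|U|N_0\Big|\le N_0/10\Big\}
\]
has probability at least $1-\delta$ under the joint law of points and spins. Given the free random-cluster configuration in $U$, the spins are obtained by assigning independent fair signs to the clusters. Call a cluster \emph{large} if it has at least $N_0/4$ vertices.

Suppose that $U$ is a square and that no cluster is large. Add the signed cluster sizes one at a time, and stop when the sum $\Sigma$ first satisfies $|\Sigma|\ge0.3N_0$. On $\mathcal G$ this happens, and then $|\Sigma|<0.55N_0$. Let $\Sigma'$ be the sum of the remaining terms. The two values $\Sigma\pm\Sigma'$ cannot both lie within $N_0/10$ of $\{\pm N_0\}$, since $\Sigma$ would then lie within $N_0/10$ of $\{0,\pm N_0\}$. So $\mathcal G$ has conditional probability at most $\frac12$.

Suppose that $U$ is a $2\times1$ rectangle and that two clusters are large. Given all other signs, three of the four possible sums are at mutual distance at least $N_0/2$. The event $\mathcal G$ confines the sum to two intervals of length $N_0/5$. So its conditional probability is at most $\frac34$.

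Thus a square contains a large cluster with probability at least $1-2\delta$. A $2\times1$ rectangle contains at most one large cluster with probability at least $1-4\delta$.

\textit{Step 3: Coarse graining.} We couple all free random-cluster measures by coupling from the past \cite{PW,HJL}. Let $p=1-e^{-2\beta}$. Attach to each edge an independent Poisson clock on $\RR$ with uniform marks. In a finite subgraph, an edge whose clock rings is opened if its mark is below a threshold, and closed otherwise. The threshold is $p$ if its ends are connected by other open edges of the subgraph, and $p/(2-p)$ if not. Run from time $-\infty$, this dynamics coalesces almost surely.

Let $\omega_U$ be the state at time $0$ for the subgraph induced by $\mX\cap U$. It has the free random-cluster law. It depends only on the points in $U$ and on the clocks of the edges between them, and it increases with $U$. The union $\omega$ of all the $\omega_U$ has the free infinite volume law.

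For $i\in\ZZ^2$ let $U_i=i+(0,1)^2$. For neighbours $i,j$ let $U_{ij}$ be the rectangle formed by $U_i$ and $U_j$. Call the bond $ij$ good if $\omega_{U_i}$ and $\omega_{U_j}$ each contain a large cluster and $\omega_{U_{ij}}$ contains at most one. In that case all large clusters of $\omega_{U_i}$ and $\omega_{U_j}$ belong to a single cluster of $\omega$.

Each bond is good with probability at least $1-8\delta$, and vertex-disjoint sets of bonds are independent. By \cite{LSS}, such a field dominates a supercritical Bernoulli percolation once $\delta$ is smaller than an absolute constant. Then $\omega$ has an infinite cluster almost surely. Since $\langle\sigma_x\rangle^+_\beta\ge\PP(x\leftrightarrow\infty\text{ in }\omega\mid\mX)$, we conclude that
\[
\beta_c\le\frac{1+ar^2}D=\frac1D+\frac{\pi a}{D^2}
\]
for all small $r$.
\end{proof}

\section{Two-scale estimates}\label{sec:twoscale}

The operator $F\mapsto r^{-2}(F-K*F)$ acts like $-\frac18\Delta$ above the scale $r$, and like multiplication by $r^{-2}$ below it. This is the division of scales used in \cite{KR}. We need it in two forms, a parametrix and a set of energy estimates. Both rest on classical properties of the Fourier transform of the disc: $\hat k(\zeta)=1-|\zeta|^2/8+O(|\zeta|^4)$, $1-\hat k\asymp|\zeta|^2\wedge1$, and $\hat k$ and all its derivatives are $O(|\zeta|^{-3/2})$. Let
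\[
\gamma(x)=(r+|x|)^{-1}1_{B_2}(x).
\]

\begin{lemma}\label{lem:param}
For $r\le\ell\le1$ there are radial functions $g_r^\ell$, supported in $B_{3\ell/4}$, such that
\begin{equation}\label{eq:param}
r^{-2}(g_r^\ell-K*g_r^\ell)=K-\vr_r^\ell,\qquad|\vr_r^\ell|\lesssim\ell^{-2}1_{B_{2\ell}}.
\end{equation}
They satisfy $|g_r^\ell(x)|\lesssim1+\log_+\frac\ell{|x|\vee r}$ and, for $|x-x'|\le2r$,
\begin{equation}\label{eq:grad}
|g_r^\ell(x)-g_r^\ell(x')|\lesssim|x-x'|\gamma(x)+|k(x/r)-k(x'/r)|\lesssim r\gamma(x).
\end{equation}
With $c_r=g_r^1(0)=\frac4\pi\log\frac1r+O(1)$ we have $g_r^\ell(0)=c_r+\frac4\pi\log\ell$. If $\ell$ stays away from zero, then $\vr_r^\ell-\vr^\ell\to0$ uniformly, and $g_r^\ell=g^\ell+O(r^3)$ outside any neighbourhood of the origin.
\end{lemma}

\begin{proof}
Let $A_0=\min(L,0)$ and $\varphi=A_0-k*A_0$. The function $\varphi$ is radial and Lipschitz, and it vanishes outside $B_2$ by the mean value property. Since $-\frac18\Delta A_0$ is the uniform probability measure on the unit circle, the expansion of $\hat k$ gives $\hat\varphi(0)=1$. Define $A_1$ by
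\[
\hat A_1=\frac{\hat k-\hat\varphi}{1-\hat k}.
\]
Numerator and denominator are analytic functions of $|\zeta|^2$ that vanish at the origin, and the zero of the denominator is simple. Hence $\hat A_1$ is smooth, with bounded derivatives of all orders. Write
\[
A_1=(\delta_0+k+k*k)*(k-\varphi)+\mathcal F^{-1}(\hat k^3\hat A_1).
\]
All derivatives of $\hat k^3\hat A_1$ are $O(|\zeta|^{-9/2})$. So $A_1-k$ is Lipschitz, and both it and its gradient decay faster than any power. The function $A=A_0+A_1$ solves $A-k*A=k$. Set
\[
g_r^\ell(x)=\eta(x/\ell)\Big(A(x/r)+\tfrac4\pi\log\tfrac\ell r\Big)=\eta(x/\ell)\Big(\tfrac4\pi\log\tfrac\ell{|x|\vee r}+A_1(x/r)\Big).
\]
The claims on $g_r^\ell$ can be read from this formula. Define $\vr_r^\ell$ by \eqref{eq:param}. If $\ell\le8r$, then $g_r^\ell$ is bounded and the bound on $\vr^\ell_r$ is clear. Otherwise $\vr_r^\ell$ vanishes on $B_{\ell/2-r}$, and $g_r^\ell=g^\ell+O((r/\ell)^3)$ outside $B_{\ell/4}$. Taylor's formula then gives $\vr_r^\ell=\vr^\ell+O(r\ell^{-3})$.
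\end{proof}

For $F\in L^2(\RR^2)$ we write $\bar F=K*F$ and
\[
\nabla_rF(y,h)=\frac{F(y+rh)-F(y)}r,\qquad|F|_r^2=\|F\|_{L^2}^2+\iint k(h)|\nabla_rF|^2\ud y\ud h .
\]

\begin{lemma}\label{lem:energy}
For $x,z\in\RR^2$, $r\le\ell\le1$ and $2\le p<\infty$,
\begin{gather}
\|\bar F\|_{H^1}+r^{-1}\|F-\bar F\|_{L^2}+\frac{\|F(\cdot+z)-F\|_{L^2}}{|z|+r}\lesssim|F|_r\lesssim r^{-1}\|F\|_{L^2},\label{eq:two}\\
\ell^{-1}\|F\|_{L^2(x+B_{2\ell})}\lesssim\log(e/\ell)|F|_r,\qquad\big\|r^{-2}1_{B_{2r}}*|F|\big\|_{L^p}\lesssim_p|F|_r.\label{eq:local}
\end{gather}
Suppose that $|F_r|_r$ is bounded and that $F_r$ is supported within distance $r$ of $U$. Then there is $f\in H^1_0(U)$ such that, along a subsequence,
\begin{equation}\label{eq:weak}
F_r\to f\text{ in }L^2,\qquad\bar F_r\to f\text{ in }H^{3/4},\qquad\nabla_rF_r\rightharpoonup h\cdot\nabla f\text{ in }L^2(\RR^2\times B_1).
\end{equation}
\end{lemma}

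\begin{proof}
By Plancherel's theorem, $|F|_r^2\asymp\int(1+|\zeta|^2\wedge r^{-2})|\hat F|^2$, which gives \eqref{eq:two}. For \eqref{eq:local} write $F=\bar F+(F-\bar F)$. The first part is controlled by the Sobolev inequality $\|\bar F\|_{L^p}\lesssim p\|\bar F\|_{H^1}$, with $p=2\log(e/\ell)$ in the first estimate. The second part is controlled by \eqref{eq:two} and Young's inequality. The first two limits in \eqref{eq:weak} follow from \eqref{eq:two} and Rellich's theorem. The third follows by moving the difference quotient onto a smooth test function.
\end{proof}

\section{The Anderson Hamiltonian on the graph}\label{sec:anderson}

In this section we prove Theorem~\ref{thm:green}. The discrete counterparts of $X,w,V,Z$ are
\begin{gather*}
X_r=g_r*\xi_r,\qquad w_r=e^{X_r},\qquad \mathsf w_r=e^{K*X_r},\\
V_r(x)=r^{-2}\Big(\int K(x-y)e^{X_r(y)-X_r(x)}\mu(\mathrm{d}y)-1\Big)-c_r,\qquad Z_r=\rho\cdot(w_r^2V_r)\circ\tau .
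\end{gather*}

\begin{proposition}\label{prop:env}
Along any sequence $r\to0$ the point processes can be coupled with $\xi$ so that, almost surely,
\[
\xi_r\to\xi\text{ in }H^{-2}_{\rm loc},\qquad \mathsf w_r\to w\text{ in }C^{3/4}(U'),\qquad Z_r\to Z\text{ in }H^{-1/2}_{\rm loc}(U'),
\]
and for all small $r$
\begin{equation}\label{eq:good}
|\rho-1|\le r^{1/4},\qquad|w_r\circ\tau-\mathsf w_r|\le r^{1/4},\qquad|Z_r|\le r^{-1/4}\qquad\text{on }U'.
\end{equation}
\end{proposition}

The proof is given in Appendix~\ref{app}. For the rest of this section we fix such a realisation.

\subsection{Quadratic forms}
Let $f$ be a function on $\mX$ that vanishes outside $U$. Expanding the square shows that $\mE_r(f)=\langle w_rf,\mA w_rf\rangle_{L^2(\mu)}$ is given by
\[
\mE_r(f)=\iint\frac{K(x-y)}{2r^2}w_r(x)w_r(y)(f(x)-f(y))^2\ud\mu\ud\mu+\int(m-V_r)w_r^2f^2\ud\mu .
\]
We use the same letter for a quadratic form and its polarisation. For functions on the plane define
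\[
\mE_r'(F)=\tfrac12\iint k(h)\mathsf w_r(y)^2|\nabla_rF|^2\ud y\ud h+\langle m\mathsf w_r^2-Z_r,\bar F^2\rangle .
\]

\begin{lemma}\label{lem:forms}
We have $|\mE_r(f,f')-\mE'_r(\tilde f,\tilde f')|\lesssim r^{1/4}|\tilde f|_r|\tilde f'|_r$. If $m$ is large, then $\mE_r(f)\asymp|\tilde f|_r^2$ for all small $r$.
\end{lemma}

\begin{proof}
Pull back both integrals in $\mE_r$ by $\tau$. The kernels of the two gradient terms then differ by $b/2r^2$, where
\[
b(y,y')=K(\tau y-\tau y')w_r(\tau y)w_r(\tau y')\rho(y)\rho(y')-K(y-y')\mathsf w_r(y)^2 .
\]
This function vanishes for $|y-y'|>2r$. The two values of $K$ agree unless $|y-y'|$ is within $3r^{3/2}$ of $r$. With \eqref{eq:good}, this shows that the integral of $|b|$ in either variable is $O(r^{1/4})$. Let
\[
\Theta(y)=r^{-2}\int_{B_{3r}}|\tilde f(y+z)-\tilde f(y)|\ud z .
\]
Then $|\tilde f(y)-\tilde f(y')|\le\Theta(y)+\Theta(y')$ for $|y-y'|\le2r$, and $\|\Theta\|_{L^2}\lesssim r|\tilde f|_r$ by \eqref{eq:two}. So the gradient terms differ by $O(r^{1/4}|\tilde f|_r^2)$. The same holds for the potential terms, by \eqref{eq:good} and \eqref{eq:two}. The first claim follows by polarisation.

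For the second claim, note that for every $\delta>0$
\[
|\langle Z_r,\bar F^2\rangle|\lesssim\|\bar F\|^2_{H^{3/4}}\le\delta|F|_r^2+C_\delta\|\bar F\|_{L^2}^2 .
\]
We choose $\delta$ small and then $m$ large.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:green}}
Part i) follows from \eqref{eq:good} and Lemma~\ref{lem:forms}. For the other two parts we freeze the coefficient at the pole of the Green function. The remainder has finite energy, and its value at the pole can be expressed through this energy. Let $\ell=\ell(x)=\min(1,\dist(x,U^c))$.

\textit{Step 1: The continuum Green function.} For $x\in U$ let $p_x=w(x)^{-1}g^\ell(\cdot-x)$. For $f\in C_c^\infty(U)$ put $e_x(f)=w(x)f(x)-\mE(p_x,f)$. By the definition of $\vr^\ell$,
\begin{equation}\label{eq:ex}
e_x(f)=w(x)\int\vr^\ell(\cdot-x)f+\tfrac18\int(w(x)^2-w^2)\nabla p_x\cdot\nabla f-\langle mw^2-Z,p_xf\rangle .
\end{equation}
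We have $|w(x)^2-w(y)^2||\nabla p_x(y)|\lesssim|x-y|^{-1/4}$ and $p_x\in W^{1,8/5}\subset H^{3/4}$. Hence $e_x$ extends continuously to $W^{1,8/5}_0(U)$. Let $u_x\in H^1_0(U)$ solve $\mE(u_x,\cdot)=e_x$. Then $\mE(p_x+u_x,f)=w(x)f(x)$ for all test functions $f$, which means that
\[
G(x,\cdot)=w(p_x+u_x).
\]
The distribution $\operatorname{div}(w^2\nabla u_x)$ lies in $W^{-1,8/3}$. Since $w$ is continuous, the Calder\'on--Zygmund estimate gives $u_x\in W^{1,8/3}_{\rm loc}(U)$. In particular $u_x$ is continuous. By density, we may take $f=u_x$ in the definition of $e_x$, and we may test the equation for $u_x$ with $p_x$. This gives $w(x)u_x(x)=e_x(p_x)+e_x(u_x)$. So the Robin function exists and
\begin{equation}\label{eq:robin}
\rob(x)=\tfrac4\pi\log\ell+e_x(p_x)+e_x(u_x).
\end{equation}

\textit{Step 2: The discrete Green function.} For $x\in\mX\cap U$ let $\mathfrak l(x)=\log(e/(\ell\vee r))$. By \eqref{eq:good}, $\int_U\mathfrak l^p\ud\mu$ is bounded for every $p$. For $\ell<r$ we use the convention $g_r^\ell=0$ and $\vr_r^\ell=K$, so that the identity in \eqref{eq:param} still holds. Define
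\[
p^r_x=\mathsf w_r(x)^{-1}g_r^\ell(\cdot-x),\qquad e_x^r(f)=T(w_rf)(x)-\mE_r(p_x^r,f).
\]
From \eqref{eq:grad} and \eqref{eq:two} we obtain
\begin{equation}\label{eq:p}
|p^r_x|_r\lesssim\log\tfrac1r,\qquad|\tilde p^r_x-p^r_x|_r\lesssim r^{1/4},\qquad|\nabla_rp^r_x|+|\nabla\bar p^r_x|\lesssim\gamma(\cdot-x).
\end{equation}
The second bound uses that an annulus of radius $r$ and width $r^{3/2}$ has area of order $r^{5/2}$. The third shows that the functions $\bar p_x^r$ are bounded in $W^{1,q}$ for all $q<2$, hence precompact in $H^{3/4}$.

The function $K(x-\tau y)w_r(\tau y)\rho(y)-\mathsf w_r(x)K(x-y)$ of $y$ is supported in $x+B_{2r}$ and has $L^2$ norm $O(r^{-3/4})$. By \eqref{eq:local},
\begin{equation}\label{eq:source}
T(w_rf)(x)=\mathsf w_r(x)\,K*\tilde f(x)+O\big(r^{1/4}\log\tfrac1r\,|\tilde f|_r\big).
\end{equation}
We combine this with \eqref{eq:param}, \eqref{eq:p} and Lemma~\ref{lem:forms}. With $F=\tilde f$, the result is
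\begin{equation}\label{eq:exr}
\begin{aligned}
e_x^r(f)={}&\mathsf w_r(x)\int\vr_r^\ell(\cdot-x)F+\tfrac12\iint k(h)\big(\mathsf w_r(x)^2-\mathsf w_r(y)^2\big)\nabla_rp^r_x\,\nabla_rF\ud y\ud h\\
&-\langle m\mathsf w_r^2-Z_r,\bar p^r_x\bar F\rangle+O(r^{1/5}|F|_r).
\end{aligned}
\end{equation}
The factor of $\nabla_rF$ in the double integral is $O(|x-y|^{-1/4})$. Using \eqref{eq:local} for the first term, we find
\[
|e_x^r(f)|\lesssim\mathfrak l(x)|\tilde f|_r,\qquad|e_x^r(p_x^r)|\lesssim1 .
\]
For the second bound we replaced $\tilde p_x^r$ by $p_x^r$ in \eqref{eq:exr}, at a cost $o(1)$. The double integral is then dominated by that of $|x-y|^{-5/4}$.

Let $u_x^r$ solve $\mE_r(u_x^r,\cdot)=e_x^r$. Then $|\tilde u_x^r|_r\lesssim\mathfrak l(x)$ by Lemma~\ref{lem:forms}. Moreover $\mE_r(p^r_x+u^r_x,f)=T(w_rf)(x)$ for all $f$, that is,
\begin{equation}\label{eq:G}
G_r(x,\cdot)=w_r(p^r_x+u^r_x).
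\end{equation}

\textit{Step 3: Uniform bounds.} By \eqref{eq:G}, \eqref{eq:good}, \eqref{eq:two} and \eqref{eq:p}, a translation by $z$ changes $G_r(x,\tau\,\cdot)$ by $O(\mathfrak l(x)(|z|+r)^{1/4})$ in $L^2$. Integrating over $x$ proves part iii).

Let $M=c_r+m$. The definition of $G_r$ gives
\begin{equation}\label{eq:resolvent}
(1+Mr^2)G_r(x,\cdot)=r^2K(x-\cdot)+T\big(w_r(p_x^r+u_x^r)\big).
\end{equation}
We have $|T(w_rf)|\circ\tau\lesssim r^{-2}1_{B_{2r}}*|\tilde f|$. Hence \eqref{eq:local} and the pointwise bound on $g_r^\ell$ yield
\begin{equation}\label{eq:Lp}
\|G_r(x,\cdot)\|_{L^p(\mu)}\lesssim_p\mathfrak l(x).
\end{equation}
Next we evaluate \eqref{eq:resolvent} at $x$. On the one hand,
\[
T(w_ru_x^r)(x)=\mE_r(p_x^r+u_x^r,u_x^r)=e_x^r(p_x^r)+e_x^r(u_x^r).
\]
On the other hand, \eqref{eq:source}, \eqref{eq:p} and \eqref{eq:param} give
\[
r^2K(0)+T(w_rp_x^r)(x)=g_r^\ell(0)+r^2\vr_r^\ell(0)+o(1).
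\]
For $\ell\ge r$ we conclude that
\begin{equation}\label{eq:robinr}
\rob_r(x)=\tfrac4\pi\log\ell+e_x^r(p_x^r)+e_x^r(u_x^r)+O(r^2/\ell^2)+o(1).
\end{equation}
For $\ell<r$ the same identities give $G_r(x,x)=O(\log^2\frac1r)$. In both cases $|\rob_r(x)|\lesssim\mathfrak l(x)^2$.

\textit{Step 4: Convergence.} Fix $x\in U$ and let $x_r=\tau x$. The factor of $\nabla_rF$ in \eqref{eq:exr} converges almost everywhere and is $O(|x_r-y|^{-1/4})$. So it converges in $L^2$. Also $\bar p^r_{x_r}\to p_x$ in $H^{3/4}$, and $\frac12\int k(h)\,h\otimes h\ud h=\frac18\mathrm{Id}$. Comparing \eqref{eq:exr} with \eqref{eq:ex}, we see that whenever $\tilde f_r\to f$ in the sense of \eqref{eq:weak},
\[
e^r_{x_r}(f_r)\to e_x(f).
\]
Likewise Lemma~\ref{lem:forms} gives $\mE_r(f_r,\psi)\to\mE(f,\psi)$ for $\psi\in C_c^\infty(U)$.

By Lemma~\ref{lem:energy} the functions $\tilde u_{x_r}^r$ have limit points in the sense of \eqref{eq:weak}. Each of them solves $\mE(u,\cdot)=e_x$, and so equals $u_x$. Therefore $e^r_{x_r}(u_{x_r}^r)\to e_x(u_x)$. Also $e_{x_r}^r(p_{x_r}^r)\to e_x(p_x)$, since the integrand in the double integral is $O(|x_r-y|^{-5/4})$.

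Now \eqref{eq:G} gives $\tilde G_r(x,\cdot)\to G(x,\cdot)$ in $L^2$, while \eqref{eq:robin} and \eqref{eq:robinr} give $\tilde\rob_r(x)\to\rob(x)$. Outside the closure of $U$ both quantities vanish for small $r$. By \eqref{eq:Lp} and $|\rob_r|\lesssim\mathfrak l^2$, the functions $\tilde G_r$ and $\tilde\rob_r$ are bounded in every $L^p$. Hence they converge in every $L^p$, which proves part ii). \qed

\appendix
\section{Stochastic bounds}\label{app}

\begin{proof}[Proof of Proposition~\ref{prop:env}]
We show that \eqref{eq:good} holds with probability tending to one, and that the three limits hold jointly in law. The coupling is then provided by Skorokhod's theorem.

\textit{Step 1: A moment bound.} Let $\|\alpha\|_*=\|\alpha\|_{L^2}+r^2\|\alpha\|_{L^\infty}$. We claim that, for bounded compactly supported kernels,
\begin{equation}\label{eq:moment}
|F|\le\alpha_1\otimes\dots\otimes\alpha_j\quad\Longrightarrow\quad\Big\|\int F\ud\xi_r^{\otimes j}\Big\|_{L^p(\PP)}\lesssim_{p,j}\prod_{i=1}^j\|\alpha_i\|_* .
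\end{equation}
For even $p$, the $p$-th moment is a sum over the partitions of the $pj$ variables without singletons. The variables of a block $B$ are identified and integrated with weight $r^{2|B|-4}$. The claim follows from
\[
r^{2|B|-4}\int\prod_{i\in B}\alpha_i\le\prod_{i\in B}\|\alpha_i\|_* .
\]
Adding a point $x$ to $\mX$ adds $r^2\delta_x$ to $\xi_r$. So \eqref{eq:moment} remains true when one or two deterministic points are added.

We write $F\prec r^s$ if $\|F\|_{L^p(\PP)}\lesssim_{p,\ve}r^{s-\ve}$ for all $p<\infty$ and $\ve>0$, uniformly in the spatial variables and in such added points. By the Mecke formula, this bound passes to the maximum over all vertices, or pairs of vertices, in a bounded set.

We have $\|K\|_*\lesssim r^{-1}$ and $\|\gamma\|_*\lesssim\log\frac1r$. For $|z|\le2r^{3/2}$, the function $k(\cdot/r)-k((\cdot+z)/r)$ has norm $O(r^{5/4})$. Hence $\rho-1\prec r^{1/2}$ on each cell, and by \eqref{eq:grad}
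\begin{equation}\label{eq:incr}
X_r(x)-X_r(x')\prec\begin{cases}r&\text{if }|x-x'|\le2r,\\ r^{5/4}&\text{if }|x-x'|\le2r^{3/2}.\end{cases}
\end{equation}

\textit{Step 2: The linear term.} The kernel $K*g_r$ converges to $g$ in $L^2$, and its gradient is $O(\gamma)$. By \eqref{eq:moment}, the increments of $K*X_r$ are $O(|x-x'|^{7/8})$ in every $L^p(\PP)$. So $K*X_r$ is tight in $C^{3/4}(U')$, by Kolmogorov's criterion. Moreover $X_r-K*X_r\prec r$ by \eqref{eq:incr}. This gives the first two bounds in \eqref{eq:good}. The fields $\xi_r$ have the covariance of white noise, and so are tight in $H^{-2}_{\rm loc}$.

\textit{Step 3: Expansion of the potential.} Write $\delta X=X_r(y)-X_r(x)$ and $\mu=\mathrm{d}y+r^2\xi_r$. By \eqref{eq:param} we have $K*X_r-X_r=-r^2(K-\vr_r)*\xi_r$. Expanding the exponential in $V_r$ to second order, we find
\[
V_r(x)=V_r^0(x)+\tfrac12\int K(x-y)(\delta X)^2\xi_r(\mathrm{d}y)+O\big(r^{-2}\max|\delta X|^3\big)
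\]
at all vertices $x$ near $U'$, with probability tending to one. Here the maximum runs over the neighbours of $x$, and
\[
V_r^0=\vr_r*\xi_r+Q_r-c_r,\qquad Q_r(x)=\int K(x-y)\Big(\delta X\,\xi_r(\mathrm{d}y)+\frac{(\delta X)^2}{2r^2}\ud y\Big).
\]
By Step 1, both error terms are $\prec r$, and $V_r^0\prec1$.

For $|x-x'|\le2r^{3/2}$ we claim that $V_r^0(x)-V_r^0(x')\prec r^{1/4}$. For the first part of $Q_r$ the difference is
\[
\int\big(K(x-y)-K(x'-y)\big)\delta X\,\xi_r(\mathrm{d}y)+K*\xi_r(x')\,\big(X_r(x')-X_r(x)\big),
\]
and \eqref{eq:moment} bounds both terms by $r^{1/4}$ in the sense of $\prec$. For the second part we put $y=x+rh$, factor the difference of squares and use both lines of \eqref{eq:incr}. For the linear part we use $\vr_r=\vr+O(r)$. This proves the claim.

Consequently, with probability tending to one, $|V_r\circ\tau|\le r^{-1/10}$ on $U'$ and $\|V_r\circ\tau-V_r^0\|_{L^2(U')}\le r^{1/5}$. This gives the third bound in \eqref{eq:good}, and shows that $Z_r-\mathsf w_r^2V_r^0\to0$ in $L^2(U')$ in probability. It remains to prove that $V_r^0$ converges to $V$.

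\textit{Step 4: The quadratic term.} We have $Q_r(x)=\iint q(x-y,x-y')\xi_r(\mathrm{d}y)\xi_r(\mathrm{d}y')$, with
\[
q(z,z')=K(z)\big(g_r(z'-z)-g_r(z')\big)+\tfrac12\int k(h)\nabla_rg_r(z,h)\nabla_rg_r(z',h)\ud h .
\]
By Lemma~\ref{lem:param}, $|q|\lesssim\gamma\otimes\gamma$, and $q(z,z')\to\frac18\nabla g(z)\cdot\nabla g(z')$ for $z,z'\ne0$. Separating the diagonal gives
\[
Q_r(x)=Q_r^{(2)}(x)+r^2\int q(x-y,x-y)\xi_r(\mathrm{d}y)+\int q(z,z)\ud z,
\]
where $Q^{(2)}_r$ is a double Wiener--It\^o integral with respect to $\xi_r$. The middle term is $O(r^2\|\gamma^2\|_{L^2})=O(r)$ in $L^2(\PP)$. By \eqref{eq:param} the last term equals
\[
g_r(0)-\int Kg_r+\int g_r(K-\vr_r)=c_r-\int g\vr+o(1).
\]

The covariance of $Q_r^{(2)}$ is $O((\gamma*\gamma)(x-x')^2)=O(1+\log^2|x-x'|)$. So $Q_r^{(2)}$ has bounded second moments in $H^{-1/4}_{\rm loc}$, and is tight in $H^{-1/2}_{\rm loc}$.

For a test function $\psi$, the kernel $\int\psi(x)q(x-y,x-y')\ud x$ has bounded support and is $O(1+|\log|y-y'||)$. By dominated convergence it tends in $L^2$ to the kernel of $\frac18\langle\wick{|\nabla X|^2},\psi\rangle$. Finally, single and double Wiener--It\^o integrals of fixed $L^2$ kernels with respect to $\xi_r$ converge jointly in law to those with respect to $\xi$ \cite{DyM}. By the It\^o isometry the same holds for kernels that converge in $L^2$. Hence $(\xi_r,K*X_r,V_r^0)$ converges in law to $(\xi,X,V)$, which completes the proof.
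\end{proof}

\begin{thebibliography}{99}
\bibitem{AC} R. Allez, K. Chouk. The continuous Anderson Hamiltonian in dimension two. arXiv:1511.02718.
\bibitem{BDM} I. Bailleul, N. V. Dang, A. Mouzard. Analysis of the Anderson operator. arXiv:2201.04705.
\bibitem{BDZ} N. Barashkov, F. C. De Vecchi, I. Zachhuber. Invariant Gibbs measure for Anderson nonlinear wave equation. Preprint, 2023.
\bibitem{BG} N. Barashkov, M. Gubinelli. A variational method for $\Phi^4_3$. \emph{Duke Math. J.} 169 (2020).
\bibitem{BZ} A. Bovier, M. Zahradn\'ik. The low-temperature phase of Kac--Ising models. \emph{J. Stat. Phys.} 87 (1997).
\bibitem{BS} A. Bowditch, R. Sun. The two-dimensional continuum random field Ising model. \emph{Ann. Probab.} 50 (2022).
\bibitem{CSZ} F. Caravenna, R. Sun, N. Zygouras. Polynomial chaos and scaling limits of disordered systems. \emph{J. Eur. Math. Soc.} 19 (2017).
\bibitem{CMP} M. Cassandro, R. Marra, E. Presutti. Corrections to the critical temperature in 2D Ising systems with Kac potentials. \emph{J. Stat. Phys.} 78 (1995).
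\bibitem{CP} M. Cassandro, E. Presutti. Phase transitions in Ising systems with long but finite range interactions. \emph{Markov Process. Related Fields} 2 (1996).
\bibitem{CL} S. Chakraborty, K. Luh. An $n^{3/5}$ localization-delocalization transition at the upper spectral edge of band random graphs. arXiv:2612.22704.
\bibitem{DKKP} A. Daletskii, Yu. Kondratiev, Yu. Kozitsky, T. Pasurek. A phase transition in a quenched amorphous ferromagnet. \emph{J. Stat. Phys.} 156 (2014).
\bibitem{DM} A. Dembo, A. Montanari. Ising models on locally tree-like graphs. \emph{Ann. Appl. Probab.} 20 (2010).
\bibitem{DyM} E. B. Dynkin, A. Mandelbaum. Symmetric statistics, Poisson point processes, and multiple Wiener integrals. \emph{Ann. Statist.} 11 (1983).
\bibitem{EMR} H. Eulry, A. Mouzard, T. Robert. Anderson stochastic quantization equation. arXiv:2401.12742.
\bibitem{FU} D. Feyel, A. S. \"Ust\"unel. Monge--Kantorovitch measure transportation and Monge--Amp\`ere equation on Wiener space. \emph{Probab. Theory Related Fields} 128 (2004).
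\bibitem{Fis} M. E. Fisher. Critical temperatures of anisotropic Ising lattices. II. General upper bounds. \emph{Phys. Rev.} 162 (1967).
\bibitem{GTS} N. Garc\'ia Trillos, D. Slep\v{c}ev. Continuum limit of total variation on point clouds. \emph{Arch. Ration. Mech. Anal.} 220 (2016).
\bibitem{Gil} E. N. Gilbert. Random plane networks. \emph{J. Soc. Indust. Appl. Math.} 9 (1961).
\bibitem{GMW} P. Grazieschi, K. Matetski, H. Weber. The dynamical Ising--Kac model in 3D converges to $\Phi^4_3$. \emph{Probab. Theory Related Fields} 191 (2025).
\bibitem{Gri} G. Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.
\bibitem{GUZ} M. Gubinelli, B. Ugurcan, I. Zachhuber. Semilinear evolution equations for the Anderson Hamiltonian in two and three dimensions. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 8 (2020).
\bibitem{HJL} O. H\"aggstr\"om, J. Jonasson, R. Lyons. Coupling and Bernoullicity in random-cluster and Potts models. \emph{Bernoulli} 8 (2002).
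\bibitem{HI} M. Hairer, M. Iberti. Tightness of the Ising--Kac model on the two-dimensional torus. \emph{J. Stat. Phys.} 171 (2018).
\bibitem{HaLa} M. Hairer, C. Labb\'e. A simple construction of the continuum parabolic Anderson model on $\RR^2$. \emph{Electron. Commun. Probab.} 20 (2015).
\bibitem{HL} A. B. Harris, T. C. Lubensky. Renormalization-group approach to the critical behavior of random-spin models. \emph{Phys. Rev. Lett.} 33 (1974).
\bibitem{KR} A. Klimek, T. C. Rosati. The spatial $\Lambda$-Fleming--Viot process in a random environment. \emph{Ann. Appl. Probab.} 33 (2023).
\bibitem{Kul} C. K\"ulske. Concentration inequalities for functions of Gibbs fields with application to diffraction and random Gibbs measures. \emph{Comm. Math. Phys.} 239 (2003).
\bibitem{Lab} C. Labb\'e. The continuous Anderson Hamiltonian in $d\le3$. \emph{J. Funct. Anal.} 277 (2019).
\bibitem{LSS} T. M. Liggett, R. H. Schonmann, A. M. Stacey. Domination by product measures. \emph{Ann. Probab.} 25 (1997).
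\bibitem{Lyo} R. Lyons. The Ising model and percolation on trees and tree-like graphs. \emph{Comm. Math. Phys.} 125 (1989).
\bibitem{MvZ} T. Matsuda, W. van Zuijlen. Anderson Hamiltonians with singular potentials. arXiv:2211.01199.
\bibitem{Mod} L. Modica. The gradient theory of phase transitions and the minimal interface criterion. \emph{Arch. Ration. Mech. Anal.} 98 (1987).
\bibitem{MW} J.-C. Mourrat, H. Weber. Convergence of the two-dimensional dynamic Ising--Kac model to $\Phi^4_2$. \emph{Comm. Pure Appl. Math.} 70 (2017).
\bibitem{Pen} M. D. Penrose. On the spread-out limit for bond and continuum percolation. \emph{Ann. Appl. Probab.} 3 (1993).
\bibitem{PW} J. G. Propp, D. B. Wilson. Exact sampling with coupled Markov chains and applications to statistical mechanics. \emph{Random Structures Algorithms} 9 (1996).
\bibitem{Sim} B. Simon. \emph{The $P(\phi)_2$ Euclidean (Quantum) Field Theory}. Princeton University Press, 1974.
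\bibitem{Tal} M. Talagrand. Transportation cost for Gaussian and other product measures. \emph{Geom. Funct. Anal.} 6 (1996).
\end{thebibliography}

\end{document}
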